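\documentclass[12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}} \newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}} \newcommand{\bW}{\mathbb{W}}
\newcommand{\bZ}{\mathbb{Z}} \newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}} \newcommand{\fp}{\mathfrak{p}}
\newcommand{\sma}{\wedge}
\newcommand{\TR}{\textnormal{TR}} \newcommand{\TC}{\textnormal{TC}}
\newcommand{\HH}{\textnormal{HH}} \newcommand{\Aut}{\textnormal{Aut}}
\newcommand{\Perf}{\textnormal{Perf}} \newcommand{\rK}{\widetilde{K}}

\begin{document}

\begin{frontmatter}

\title{The algebraic $K$-groups of $\bZ[C_p]$}
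\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the higher algebraic $K$-groups of the integral group ring of a cyclic group of prime order $p$, in all degrees and with all extensions resolved, in terms of the $K$-groups of $\bZ$ and the $K$-groups of $\bZ[\zeta_p]$ relative to the prime above $p$. We also give the corresponding $p$-primary calculation, in degrees at least $4p-2$, for every finite group with a Sylow subgroup of odd prime order $p$. One input is the $RO(S^1)$-graded $\TR$-theory of finite fields.
\end{abstract}

\end{frontmatter}

\section{Introduction}

The integral group ring of a finite group $\Gamma$ was one of the first rings whose algebraic $K$-theory was studied, because finiteness obstructions and Whitehead torsion take their values there. Much is known in degrees $0$ and $1$ \cite{Ol}, and there are results in degree $2$, such as Dunwoody's calculation of $K_2(\bZ[C_2])$ and $K_2(\bZ[C_3])$ \cite{Du}. The higher groups $K_q(\bZ[\Gamma])$ are finitely generated and of known rank \cite{Ku}. To our knowledge, however, their torsion has not been determined in all degrees for any nontrivial $\Gamma$, even if the $K$-theory of number rings is taken as given. In this paper we solve this problem for the cyclic group $C_p$ of prime order.

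Over a finite field the situation is better, thanks to trace methods. These compare $K(A)$ with the topological cyclic homology $\TC(A)$, which is assembled from fixed points of the topological Hochschild homology $T(A)$. Hesselholt and Madsen computed the $K$-groups of modular group algebras of cyclic groups in this way \cite{HeMa97b}, and Moselle has recently treated elementary abelian groups \cite{Mo}. Over the integers, trace methods give structural information. The assembly map for $\TC$ is understood through \cite{LRRV, HeNi}, the failure of excision is measured by $\TC$ \cite{GeHe}, and there are bounds for the exponents of Nil groups \cite{CMPT}.

Let $\cO=\bZ[\zeta_p]$ and $\fp=(1-\zeta_p)$. The augmentation gives a splitting
\[ K_q(\bZ[C_p]) = K_q(\bZ) \oplus \rK_q(\bZ[C_p]). \]
The projection $\bZ[C_p] \to \cO$ identifies the augmentation ideal with $\fp$, so it induces a map
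\[ \rho_q : \rK_q(\bZ[C_p]) \to K_q(\cO,\fp). \]
The fiber of this map is known. Land and Tamme \cite{LaTa} express it through the $K$-theory of a ring spectrum, the connective cover of $\bZ^{tC_p}$, an example also studied in unpublished work of Krause and Nikolaus. This ring spectrum is equivalent to $T(\bF_p)$ \cite{NiSc}, and Bay{\i}nd{\i}r and Moulinos computed its $K$-groups \cite{BaMo}; see also \cite{BaLa}. As for the coordinate axes over $\bF_p$ \cite{He07}, the fiber has trivial homotopy in odd degrees, and in degree $2n$ it has the group of big Witt vectors
\begin{equation} \label{eq:Witt}
\bW_n = \bW_n(\bF_p) \cong \bigoplus_{1 \leq j \leq n,\ p \nmid j} \bZ/p^{s(n,j)}.
\end{equation}
Here $s(n,j)$ is the number of integers $r \geq 0$ with $jp^r \leq n$. What remains is to find the boundary maps $K_{2n+1}(\cO,\fp) \to \bW_n$ and to solve the extension problems.

Our approach involves $RO(S^1)$-graded $\TR$-groups of the kind calculated by Angeltveit and Gerhardt \cite{AnGe}. The summands in Equation \ref{eq:Witt} are groups $\TR^{r+1}_{2n-\lambda}(\bF_p)$, and from this description we read off the action of $\Aut(C_p)$. As in \cite{AnGe}, we separate a stable range, governed by periodicity, from an unstable range, where we filter by homotopy orbit spectra and count orders. We also borrow the device of resolving extensions by working with $\bZ/p^l$ coefficients for all $l$. The reason there is a stable range here is that the exponent of $\bW_n$ is about $n$, while the Hurewicz image of a class of degree $2n+1$ in the $K$-theory of a $p$-adic field is divisible by about $p^{n/(p-1)}$.

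The following is our main result.

\begin{theorem} \label{thm:main}
Let $p$ be any prime and let $n \geq 1$.
\begin{enumerate}
\item The map $\rho_{2n}$ is split surjective, and
\[ K_{2n}(\bZ[C_p]) \cong K_{2n}(\bZ) \oplus K_{2n}(\cO,\fp) \oplus
\begin{cases} \bW_{n-1}(\bF_p) & \text{if $n \leq p$,} \\ \bW_n(\bF_p) & \text{if $n>p$.} \end{cases} \]
\item The map $\rho_{2n+1}$ is injective. Its cokernel has order $p$ if $n \leq p$ and is trivial if $n>p$.
\end{enumerate}
\end{theorem}

The groups $K_q(\bZ)$ and $K_q(\cO,\fp)$ are arithmetic invariants, described by \'etale cohomology \cite[Chapter VI]{We}, and we have nothing to add about them. If $p$ is an odd regular prime they have no $p$-torsion in positive even degrees, so the $p$-primary part of $K_{2n}(\bZ[C_p])$ is exactly $\bW_{n-1}$ or $\bW_n$. For $p=2$, the calculation of $K_*(\bZ)$ in \cite{RoWe} gives the following values of $\rK_q(\bZ[C_2])_{(2)}$:
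\[ \begin{array}{c|ccccccc}
q & 2 & 3 & 4 & 5 & 6 & 7 & 8 \\ \hline
 & \bZ/2 & \bZ/8 & \bZ/2 & \bZ_{(2)} & \bZ/4 \oplus \bZ/2 & \bZ/16 & \bZ/8 \oplus \bZ/2
\end{array} \]

The argument in the stable range applies to other groups as well. To state the result we need some notation. Suppose $\Gamma$ has a Sylow $p$-subgroup $P$ of order $p$. Write its normalizer as $P \rtimes H$, and let $H_0$ be the kernel of $H \to \Aut(P)$. The cyclic group $H/H_0$ acts on the set of conjugacy classes of $H_0$. Let $r_j$ be the number of orbits whose stabilizer has order dividing $j$.

\begin{theorem} \label{thm:Sylow}
Let $p$ be odd, let $\Gamma$ be a finite group with a Sylow $p$-subgroup of order $p$, and let $n \geq 2p-1$. Then
\begin{align*}
K_{2n+1}(\bZ[\Gamma];\bZ_p) & \cong K_{2n+1}(\bZ[1/p][\Gamma];\bZ_p), \\
K_{2n}(\bZ[\Gamma];\bZ_p) & \cong K_{2n}(\bZ[1/p][\Gamma];\bZ_p) \oplus \bigoplus_{1 \leq j \leq n,\ p \nmid j} \big( \bZ/p^{s(n,j)} \big)^{r_j}.
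\end{align*}
\end{theorem}

\noindent
This covers, for example, every odd prime divisor of the order of a group of square-free order. We make no claims about groups whose order is divisible by $p^2$.

\subsection{Organization}
In \S \ref{s:sequence} we set up the cofiber sequence used throughout the paper and recall the $K$-theory of local fields. In \S \ref{s:TR} we express its third term through $RO(S^1)$-graded $\TR$-groups, keeping track of the group actions. The next three sections determine the boundary map for odd $p$. In \S \ref{s:stable} we show that it vanishes in the stable range, in \S \ref{s:Bott} we bound its image in the remaining degrees, and in \S \ref{s:orbits} we use a homotopy orbit spectrum to show that the bound is attained. In \S \ref{s:two} we treat the prime $2$. In \S \ref{s:proofs} we prove Theorems \ref{thm:main} and \ref{thm:Sylow}.

\section{The fundamental cofiber sequence} \label{s:sequence}

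From now on all spectra are $p$-completed unless we say otherwise, and $K_q$ denotes homotopy of the completed spectrum. Let $L=\bQ_p(\zeta_p)$, let $\Delta=\Aut(C_p)$, and let $\omega : \Delta \to \bZ_p^\times$ be the Teichm\"uller character. Since $\Delta$ has order $p-1$, a spectrum or $\bZ_p$-module $X$ with an action of $\Delta$ splits into eigenspaces $X^{\omega^i}$.

For a finite group $\Gamma$, let $\cS(\Gamma)$ be the idempotent completion of the stable $\infty$-category $D^b(\bZ_p[\Gamma])/\Perf(\bZ_p[\Gamma])$, and put
\[ E(\Gamma) = \tau_{\geq 2} K(\cS(\Gamma)). \]
The maps $K(\bZ[\Gamma]) \to K(\bZ[1/p][\Gamma])$ and $K(\bZ_p[\Gamma]) \to K(\bQ_p[\Gamma])$ have the same fiber $F$, the $K$-theory of perfect complexes with $p$-power torsion homology. There are localization sequences
\begin{gather*}
K(\bZ_p[\Gamma]) \to G(\bZ_p[\Gamma]) \to K(\cS(\Gamma)), \\
G(\bF_p[\Gamma]) \to G(\bZ_p[\Gamma]) \to K(\bQ_p[\Gamma]),
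\end{gather*}
and together they give a cofiber sequence $F \to G(\bF_p[\Gamma]) \to K(\cS(\Gamma))$. By d\'evissage and Quillen's calculation for finite fields, the middle term is concentrated in degree $0$. Hence $E(\Gamma) \simeq \tau_{\geq 2} \Sigma F$. We will see that $\pi_2 E(\Gamma)=0$ in the cases we consider, and we then have a map of cofiber sequences
\begin{equation} \label{eq:general}
\xymatrix{ \tau_{\geq 2} K(\bZ[\Gamma]) \ar[r] \ar[d] & \tau_{\geq 2} K(\bZ[1/p][\Gamma]) \ar[r]^-\partial \ar[d] & E(\Gamma) \ar[d]^= \\
\tau_{\geq 2} K(\bZ_p[\Gamma]) \ar[r] & \tau_{\geq 2} K(\bQ_p[\Gamma]) \ar[r]^-\partial & E(\Gamma). }
\end{equation}
The map $G(\bZ_p[\Gamma]) \to K(\bQ_p[\Gamma])$ is an equivalence after applying $\tau_{\geq 2}$. Under this equivalence $\partial$ is induced, up to sign, by the quotient functor to $\cS(\Gamma)$.

For $\Gamma=C_p$ we write $E=E(C_p)$. Splitting off the contribution of the trivial group, we get the $\Delta$-equivariant diagram
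\begin{equation} \label{eq:fund}
\xymatrix{ \tau_{\geq 2} \rK(\bZ[C_p]) \ar[r] \ar[d] & \tau_{\geq 2} K(\cO[1/p]) \ar[r]^-\partial \ar[d] & E \ar[d]^= \\
\tau_{\geq 2} \rK(\bZ_p[C_p]) \ar[r] & \tau_{\geq 2} K(L) \ar[r]^-\partial & E. }
\end{equation}
The extension problems in these sequences will be solved by means of the following lemma.

\begin{lemma} \label{lem:split}
Let $X \to Y \xrightarrow{\partial} Z$ be a cofiber sequence with $\pi_{2n} Z=0$. Suppose the cokernel $C$ of $\partial$ on $\pi_{2n+1}$ is killed by $p^s$, and that the composite
\[ \pi_{2n+1}(Y;\bZ/p^l) \xrightarrow{\partial} (\pi_{2n+1} Z)/p^l \to C/p^l \]
is zero for $1 \leq l \leq s$. Then $0 \to C \to \pi_{2n} X \to \pi_{2n} Y \to 0$ splits.
\end{lemma}

\begin{proof}
The composite factors through the Bockstein surjection onto the $p^l$-torsion in $\pi_{2n} Y$. Up to sign, the resulting map to $C/p^l$ is the connecting map of the short exact sequence. Hence $C \cap p^l \pi_{2n} X=p^l C$ for $l \leq s$, and therefore for all $l$. A pure subgroup of finite exponent is a direct summand.
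\end{proof}

Now let $p$ be odd and let $M$ be a finite extension of $\bQ_p$. Hesselholt and Madsen \cite{HeMa03} proved that the $K$-theory of $M$ agrees in positive degrees with its \'etale $K$-theory \cite{DwFr}. Thus for $n \geq 1$ we have
\begin{equation} \label{eq:odd}
K_{2n+1}(M;\bZ/p^l) \cong H^1(M,\bZ/p^l(n+1))
\end{equation}
and an exact sequence
\begin{equation} \label{eq:even}
0 \to H^2(M,\bZ/p^l(n+1)) \to K_{2n}(M;\bZ/p^l) \to H^0(M,\bZ/p^l(n)) \to 0,
\end{equation}
whose left hand term is the subgroup $K_{2n}(M)/p^l$. These identifications are compatible with products and transfers. For $l=1$, multiplication by $v_1$ is given on each term by the isomorphism $\bZ/p(i) \cong \bZ/p(i+p-1)$.

For $M=L$, local duality and the Euler characteristic formula give
\begin{equation} \label{eq:KL}
\begin{aligned}
K_{2n}(L) & \cong \bZ/p^{1+\nu_p(n)}, \\
K_{2n+1}(L) & \cong \bZ_p[\Delta] \oplus \bZ/p^{1+\nu_p(n+1)},
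\end{aligned}
\end{equation}
where $\Delta$ acts on the two finite cyclic groups through $\omega^n$ and $\omega^{n+1}$, respectively.

\section{The spectrum $E$ and the $\TR$--groups of finite fields} \label{s:TR}

Let $k$ be a finite field of characteristic $p$ and $\lambda$ a finite dimensional complex $S^1$-representation. Write $d_i(\lambda)=\dim_\bC \lambda^{C_{p^i}}$ and
\[ \TR^{r+1}_{q-\lambda}(k)=\pi_q (T(k) \sma S^\lambda)^{C_{p^r}}. \]
We recall the following from \cite[Proposition 9.1]{HeMa97}; for $k=\bF_p$ see also \cite[\S 8]{AnGe}. These groups vanish for odd $q$, and
\begin{equation} \label{eq:TR}
\TR^{r+1}_{2n-\lambda}(k) \cong W_s(k), \qquad s=\#\{ 0 \leq i \leq r : d_i(\lambda) \leq n \}.
\end{equation}
The restriction map $R$ out of this group is an isomorphism if $n<d_0(\lambda)$. If $n \geq d_0(\lambda)$, the iterated Frobenius maps it onto $\TR^1_{2n-\lambda}(k) \cong k$.

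The groups in the next proposition were found by Bay{\i}nd{\i}r and Moulinos \cite{BaMo}. We go through the calculation because we need the action of $\Delta$.

\begin{proposition} \label{prop:E}
The spectrum $E$ is an $H\bZ_p$-module with $\pi_{2n} E=0$ and $\pi_{2n+1} E \cong \bW_n$. The group $\Delta$ acts through $\omega^j$ on the summand indexed by $j$ in Equation \ref{eq:Witt}.
\end{proposition}

\begin{proof}
The morphism groups in $\cS(C_p)$ are Tate cohomology groups \cite{Bu}, so they are killed by $p$. Every module is therefore a retract in $\cS(C_p)$ of a complex with finite length homology. It follows that the trivial module $\bZ_p$ generates $\cS(C_p)$. Its endomorphism ring spectrum is the $E_\infty$ ring $\bZ^{tC_p}$ \cite[\S I.3]{NiSc}, with homotopy $\bF_p[x^{\pm 1}]$ and $|x|=2$. The group $\Delta$ acts on $\pi_2=\hat{H}^{-2}(C_p,\bZ)=C_p$ through $\omega$.

Let $D=\tau_{\geq 0} \bZ^{tC_p}$. By the Hopkins--Mahowald theorem (see \cite{MNN}) there is an $E_2$ map $\bF_p \to D^{h\Delta}$. When $p=2$ we take it to be an $E_\infty$ map, as we may by \cite[Corollary IV.4.13]{NiSc}. This makes $D$ an $\bF_p$-algebra with an action of $\Delta$, and as such it is the free associative algebra on $\Sigma^2 \bF_p$ with $\Delta$ acting through $\omega$.

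The perfect $D$-modules that vanish after inverting $x$ have a bounded $t$-structure whose heart consists of the finite $\bF_p$-vector spaces. So the theorem of the heart \cite{Ba} gives a cofiber sequence $K(\bF_p) \to K(D) \to K(\bZ^{tC_p})$. Combining this with the Dundas--Goodwillie--McCarthy theorem \cite{DGM}, we find
\[ E \simeq \tau_{\geq 2} K(D) \simeq \widetilde{\TC}(D), \]
where the tilde denotes the fiber of the map induced by $D \to \bF_p$. This is a module over $K(\bF_p)=H\bZ_p$.

Give $x$ weight $1$. For $w \geq 1$, the weight $w$ summand of $T(D)$ is
\[ T(\bF_p) \sma S^{\lambda_w} \sma (S^1/C_w)_+, \qquad \lambda_w=\bC(1) \oplus \ldots \oplus \bC(w), \]
because $\lambda_w$ restricts to the regular representation of $C_w$. The cyclotomic structure links weight $w$ to weight $pw$, and as in \cite{HeMa97b, BaMo} we obtain
\begin{equation} \label{eq:product}
\pi_q E \cong \prod_{p \nmid j} \lim_R \TR^{r+1}_{q-1-\lambda_{jp^r}}(\bF_p).
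\end{equation}
Since $d_i(\lambda_{jp^r})=jp^{r-i}$, Equation \ref{eq:TR} shows that the $j$'th factor is $\bZ/p^{s(n,j)}$ for $q=2n+1$ and zero for even $q$. Finally, $\Delta$ acts on the homotopy of the weight $jp^r$ summand through $\omega^{jp^r}=\omega^j$. Passing to eigenspaces commutes with $\TC$, so $\Delta$ acts on the $j$'th factor in the same way.
\end{proof}

\begin{proposition} \label{prop:EGamma}
Suppose $\Gamma$ has a Sylow $p$-subgroup $P$ of order $p$. Then $E(\Gamma)$ is an $H\bZ_p$-module with $\pi_{2n} E(\Gamma)=0$ and
\[ \pi_{2n+1} E(\Gamma) \cong \bigoplus_{1 \leq j \leq n,\ p \nmid j} \big( \bZ/p^{s(n,j)} \big)^{r_j}. \]
\end{proposition}

\begin{proof}
Let $N=P \rtimes H$ be the normalizer of $P$. For $g \notin N$ the group $N \cap gNg^{-1}$ has order prime to $p$, so by the double coset formula induction $\cS(N) \to \cS(\Gamma)$ is fully faithful. Its adjoint, restriction, detects perfect complexes. Hence it is an equivalence.

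The simple $\bF_p[N]$-modules are trivial on $P$, so $\bZ_p[N/P]$ generates $\cS(N)$. By the double coset formula again, its endomorphism ring spectrum is the twisted group ring $\bZ^{tP} \rtimes H$. Since $\bF_p[H]$ is semisimple, the previous proof gives $E(\Gamma) \simeq \widetilde{\TC}(D \rtimes H)$, where the tilde again denotes the part of positive weight. This is a module over $K(\bF_p)$.

The spectrum $\widetilde{T}(D \rtimes H)$ is the homotopy orbit spectrum of $H$ acting on $\bigvee_{h \in H} \widetilde{T}(D;D_h)$, where $D_h$ is the bimodule $D$ twisted by $h$. In weight $w \geq 1$, the spectrum $T(D;D_h)$ is the cofiber of multiplication by $\omega(h)-1$ on $\Sigma^{2w} T(\bF_p)$. This is zero unless $h \in H_0$. So the natural map of cyclotomic spectra $\widetilde{T}(D[H_0])_{hH} \to \widetilde{T}(D \rtimes H)$ is an equivalence, and as the order of $H$ is prime to $p$ we get
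\[ \pi_* E(\Gamma) \cong \widetilde{\TC}_*(D[H_0])_H. \]

The ring $\bF_p[H_0]$ is Morita equivalent to a product of finite fields. Hence $\widetilde{\TC}_*(D[H_0])$ is given by Equation \ref{eq:product} with these fields in place of $\bF_p$. It vanishes in even degrees, and in degree $2n+1$ its $j$'th factor is a free $\bZ/p^s$-module, where $s=s(n,j)$. By the surjectivity of the Frobenius, the natural map to the summand of $T_{2n+1}(D[H_0])$ of weight $jp^{s-1}$ is reduction modulo $p$. As an $H$-module, that summand is $\HH_0(\bF_p[H_0])$ twisted by $\omega^j$. Now $\HH_0(\bF_p[H_0])$ is the permutation module on the conjugacy classes of $H_0$, so the coinvariants have dimension $r_j$.
\end{proof}

\section{The boundary map in the stable range} \label{s:stable}

In this section and the next two we assume that $p$ is odd. We use two facts: the target of $\partial$ is an $H\bZ$-module, and the source is $v_1$-periodic.

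\begin{lemma} \label{lem:homology}
Let $Y=K(M)$ for a finite extension $M$ of $\bQ_p$, let $a \geq 2$ be even, and let $b=a+2p-2$. Then $\tau_{\geq b} Y \to \tau_{\geq a} Y$ is zero in mod $p$ homology.
\end{lemma}

\begin{proof}
Let $Z=\tau_{\geq a} Y$. We have $\pi_q(Z;\bZ/p)=\pi_q(Y;\bZ/p)$ for $q>a$, and $\pi_a(Z;\bZ/p)=(\pi_a Y)/p$. By Equations \ref{eq:odd} and \ref{eq:even}, multiplication by $v_1$ on $\pi_*(Z;\bZ/p)$ is injective, it is onto in degrees above $b$, and its image in degree $b$ is $(\pi_b Y)/p$.

Let $V(1)=S/(p,v_1)$. It follows that $Z \sma V(1)$ has no homotopy above degree $b$, and that the composite
\[ \tau_{\geq b} Y \to Z \to Z \sma V(1) \]
is zero on $\pi_b$. The composite is therefore null. The second map is injective in mod $p$ homology, which proves the lemma.
\end{proof}

\begin{theorem} \label{thm:stable}
Let $Y$ be a finite wedge of spectra $K(M)$ as above and let $\partial : \tau_{\geq 2} Y \to Z$ be any map to an $H\bZ$-module. If $n>l(p-1)$, then $\partial$ is zero on $\pi_{2n+1}(-;\bZ/p^l)$.
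\end{theorem}

\begin{proof}
A map that is zero in mod $p$ homology sends $H_*(-;\bZ/p^l)$ into the image of $H_*(-;\bZ/p^{l-1})$. By induction, a composite of $l$ such maps is zero in mod $p^l$ homology. Since $2n \geq 2+l(2p-2)$, Lemma \ref{lem:homology} shows that $\tau_{\geq 2n} Y \to \tau_{\geq 2} Y$ is zero in mod $p^l$ homology. This map is onto on $\pi_{2n+1}(-;\bZ/p^l)$, so the mod $p^l$ Hurewicz map of $\tau_{\geq 2} Y$ vanishes in degree $2n+1$. As $Z$ is an $H\bZ$-module, $\partial$ factors through $H\bZ \sma \tau_{\geq 2} Y$.
\end{proof}

\begin{corollary} \label{cor:stable}
In the situation of Theorem \ref{thm:stable}, let $n \geq 2p-1$ and $s=s(n,1)$. Then $\partial$ is zero on $\pi_{2n+1}(-;\bZ/p^l)$ for $l \leq s$. If $\pi_{2n+1} Z$ is killed by $p^s$, then $\partial$ is zero on $\pi_{2n+1}$.
\end{corollary}

\begin{proof}
We need $n>s(p-1)$. For $s=2$ this is the assumption, and for $s \geq 3$ we have $n \geq p^{s-1}>s(p-1)$. The last statement follows by taking $l=s$.
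\end{proof}

\section{Multiples of Bott elements} \label{s:Bott}

Below the stable range we show that $\partial$ vanishes on most classes by lifting them to the group ring. The classes we use are those introduced by Soul\'e \cite{So}. Let $\beta_l \in K_2(\bZ[C_{p^l}];\bZ/p^l)$ be the Bott element, the image of the generator of $\pi_2(BC_{p^l};\bZ/p^l)$. It has augmentation zero. Multiplication by $\beta_l^n$ identifies $M^\times/p^l$ with $K_{2n+1}(M;\bZ/p^l)$ for $M=\bQ_p(\zeta_{p^l})$, by Equation \ref{eq:odd}.

\begin{lemma} \label{lem:cn}
For each $n \geq 1$ there is a class $c_n \in K_{2n+1}(\cO[1/p])^{\omega^n}$ whose mod $p$ reduction is $\beta_1^n \cdot \{p\}$. The image of $\partial : K_{2n+1}(L;\bZ/p) \to \bW_n/p$ is generated by the class of $\partial(c_n)$.
\end{lemma}

\begin{proof}
The class $\beta_1^n \cdot \{p\}$ lies in the $\omega^n$-eigenspace. By the Quillen--Lichtenbaum theorem \cite[Chapter VI]{We}, its Bockstein lies in the finite group
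\[ K_{2n}(\cO[1/p])^{\omega^n} \cong H^2(\cO[1/p],\bZ_p(n+1))^{\omega^n}. \]
The mod $p$ reduction of this group is $H^2(\bZ[1/p],\mu_p)$. That is zero, because $\bZ[1/p]$ has trivial Picard group and no odd torsion in its Brauer group. So the Bockstein vanishes and $c_n$ exists.

The valuation of $p$ in $L$ is $p-1$, so $L^\times/p$ is generated by $p$ and the units. Each unit lifts to a unit $u$ of $\bZ_p[C_p]$, and $\beta_1^n \cdot \{u\}$ lies in $\rK_{2n+1}(\bZ_p[C_p];\bZ/p)$. Its image in $K_{2n+1}(L;\bZ/p)$ is therefore killed by $\partial$.
\end{proof}

For $n \leq p$ we define a subgroup $Z_n \subset \bW_n$ of order $p$ as follows. If $n<p$, it is the summand indexed by $j=n$, which is the $\omega^n$-eigenspace. If $n=p$, it is $p\bW_p$, which lies in the summand $\bZ/p^2$ indexed by $j=1$. In both cases $\bW_n/Z_n \cong \bW_{n-1}$.

\begin{corollary} \label{cor:upper}
For $n \leq p$, the image of $\partial : K_{2n+1}(L) \to \bW_n$ is generated by $\partial(c_n)$ and is contained in $Z_n$.
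\end{corollary}

\begin{proof}
If $n<p$ then $\bW_n$ is killed by $p$, and this is Lemma \ref{lem:cn}. If $n=p$, the image lies in $p\bW_p$ by Theorem \ref{thm:stable} with $l=1$, so it is the image of the $\omega$-eigenspace. By Equation \ref{eq:KL} that eigenspace is $\bZ_p$. It is generated by $c_p$, which is nonzero modulo $p$.
\end{proof}

The degrees between this range and the stable range need one more Bott element.

\begin{proposition} \label{prop:middle}
If $p<n<2p-1$, then $\partial$ is zero on $K_{2n+1}(L;\bZ/p^l)$ for $l=1,2$, and hence on $K_{2n+1}(L)$.
\end{proposition}

\begin{proof}
The case $l=1$ follows from Theorem \ref{thm:stable}. The group $\bW_n$ has exponent $p^2$, so for $l=2$ the image lies in $p\bW_n$. Only the summand $j=1$ contributes to $p\bW_n$. It therefore suffices to show that $\partial$ vanishes on $K_{2n+1}(L;\bZ/p^2)^\omega$.

Let $L'=\bQ_p(\zeta_{p^2})$. Since $p \nmid n$, a generator of $\textnormal{Gal}(L'/L)$ acts on $\bZ/p^2(-n)$ as $1+pa$ with $p \nmid a$. The invariants are then the multiples of $p$, and they are all norms, so the Tate cohomology of this module vanishes. Thus restriction from $L$ to $L'$ is injective on $H^1(-,\bZ/p^2(-n))$. By local duality, corestriction is surjective on $H^1(-,\bZ/p^2(n+1))$. In other words, the map
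\[ \theta : L'^\times/p^2 \to K_{2n+1}(L;\bZ/p^2), \qquad \theta(u)=\textnormal{tr}_{L'/L}(\beta_2^n \cdot \{u\}), \]
is onto. Regard $\Delta$ as a subgroup of $\textnormal{Gal}(L'/\bQ_p)$. Then $\theta$ maps the $\omega^{1-n}$-eigenspace onto the $\omega$-eigenspace. In our range $\omega^{1-n} \neq 1$, so every class in the former is represented by a unit $u$.

Lift $u$ to a unit of $\bZ_p[C_{p^2}]$ and let $z \in K_{2n+1}(\bZ_p[C_p];\bZ/p^2)$ be the transfer of $\beta_2^n \cdot \{u\}$ to the subgroup $C_p$. Because $\bZ_p[C_{p^2}] \otimes_{\bZ_p[C_p]} L=L'$, the image of $z$ in the $K$-theory of $L$ is $\theta(u)$. The $\omega$-component of $z$ has the same image, and it has augmentation zero since $\omega \neq 1$. Hence $\partial \theta(u)=0$.
\end{proof}

\section{The homotopy orbit spectrum and the unstable range} \label{s:orbits}

It remains to show that $\partial$ is nonzero for $n \leq p$. We do this by bounding the order of $\rK_{2n}(\bZ_p[C_p])$ in a second way. By \cite{HeMa97}, this group is $\widetilde{\TC}_{2n}(\bZ[C_p])$.

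The spectrum $T(\bZ[C_p])$ is a wedge of summands indexed by the elements $g \in C_p$, and the cyclotomic Frobenius takes the summand of $g$ to that of $g^p=1$. The summand of $1$ is $T(\bZ) \sma BC_{p+}$. On the quotient by this summand the Frobenius is null, so its $\TC$ is a suspended homotopy orbit spectrum. This gives the cofiber sequence of \cite[\S 1.4]{HeNi},
\begin{equation} \label{eq:orbits}
A \to \widetilde{\TC}(\bZ[C_p]) \to B, \qquad A=\TC(\bZ) \sma BC_p, \quad B=\bigvee_{g \neq 1} \Sigma T(\bZ)_{hS^1},
\end{equation}
where the circle acts on $T(\bZ)$ through its $p$-fold covering of itself. The sequence is $\Delta$-equivariant by naturality, and $\Delta$ permutes the summands of $B$ freely. So each eigenspace of $B$ is equivalent to a single summand.

By B\"okstedt's calculation, $T_{2i-1}(\bZ)=\bZ_p/i$ and $T_{2i}(\bZ)=0$ for $i \geq 1$. The homotopy orbit spectral sequence then shows that
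\begin{equation} \label{eq:B}
\pi_{2n} B=0 \text{ for $n<p$}, \qquad |\pi_{2p} B^\omega| \leq p.
\end{equation}
For $A$ we use the spectral sequence
\[ E^2_{s,t}=\widetilde{H}_s(C_p;\TC_t(\bZ)) \Longrightarrow \pi_{s+t} A. \]
For $i \geq 1$, the group $E^2_{2i-1,t}$ is $\TC_t(\bZ)/p$ and $E^2_{2i,t}$ is the $p$-torsion in $\TC_t(\bZ)$, and $\Delta$ acts on both through $\omega^i$. We recall from \cite{BoMa} that $\TC_t(\bZ)=0$ for $t<-1$. In the range $-1 \leq t \leq 2p-1$ there is one summand $\bZ_p$ for $t=0$ and for each odd $t$, one summand $\bZ/p$ for $t=2p-3$ and for $t=2p-2$, and nothing else.

\begin{proposition} \label{prop:lower}
For $n \leq p$, the class $\partial(c_n)$ generates $Z_n$.
\end{proposition}

\begin{proof}
Suppose not. Then $\partial$ is zero on $K_{2n+1}(L)$ by Corollary \ref{cor:upper}. The bottom row of Diagram \ref{eq:fund} and Equation \ref{eq:KL} give
\[ |\rK_{2n}(\bZ_p[C_p])^{\omega^n}| = |\bW_n^{\omega^n}| \cdot |K_{2n}(L)| =
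\begin{cases} p^2 & \text{if $n<p$,} \\ p^4 & \text{if $n=p$.} \end{cases} \]
We show that the group is smaller than this.

Case 1: $n<p$. In total degree $2n$, the only nonzero term in the $\omega^n$-eigenspace of the spectral sequence is $E^2_{2n-1,1}=\bZ/p$. By Equations \ref{eq:orbits} and \ref{eq:B}, the group has order at most $p$.

Case 2: $n=p$. In total degrees at most $2p$, the $\omega$-eigenspace lies in the columns $s=1$, $2$, $2p-1$ and $2p$. Its nonzero terms in total degrees $2p$ and $2p-1$ are, respectively,
\[ E^2_{1,2p-1},\ E^2_{2,2p-2},\ E^2_{2p-1,1} \qquad \text{and} \qquad E^2_{1,2p-2},\ E^2_{2,2p-3},\ E^2_{2p-1,0}, \]
and each is $\bZ/p$. We claim that the last three consist of permanent cycles. For the first two of them there is no possible target. The third comes from the corresponding spectral sequence for the sphere. There the only possible differential is dual to $P^1 : H^1(C_p;\bF_p) \to H^{2p-1}(C_p;\bF_p)$, which is zero by instability. This proves the claim.

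A class in total degree $2p-1$ can therefore disappear only together with one in total degree $2p$, so $|\pi_{2p} A^\omega| \leq |\pi_{2p-1} A^\omega|$. Now consider the exact sequence
\[ \pi_{2p} A^\omega \to \rK_{2p}(\bZ_p[C_p])^\omega \to \pi_{2p} B^\omega \to \pi_{2p-1} A^\omega \to \rK_{2p-1}(\bZ_p[C_p]). \]
The last group injects into $K_{2p-1}(L)$ because $\pi_{2p} E=0$. Its torsion subgroup thus has order at most $p^2$, and so does the image of the last map. Hence
\[ |\rK_{2p}(\bZ_p[C_p])^\omega| \leq \frac{|\pi_{2p} A^\omega| \cdot |\pi_{2p} B^\omega| \cdot p^2}{|\pi_{2p-1} A^\omega|} \leq p^3. \qedhere \]
\end{proof}

\section{The prime $2$} \label{s:two}

Let $p=2$, so that $\cO=\bZ$. Here we work directly with the top row of Diagram \ref{eq:fund}. By the work of B\"okstedt, Dwyer--Friedlander and Rognes--Weibel (see \cite{RoWe}), $K(\bZ[1/2])$ is the pullback of $ko \to ku \leftarrow K(\bF_3)$. So there is a cofiber sequence
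\[ \Sigma ku \to K(\bZ[1/2]) \to ko. \]
In positive degrees the image of the second map on homotopy is the torsion in $\pi_* ko$, which is hit by Adams' elements $\mu_{8k+1}, \mu_{8k+2} \in \pi_* S$ of order $2$ \cite{Ad}. Passing to connective covers we get a map
\[ f : \Sigma^3 ku \to \tau_{\geq 2} K(\bZ[1/2]) \simeq \tau_{\geq 2} K(\bZ). \]
For $q \geq 2$, the group $K_q(\bZ)$ is generated by the images of $f$ and of $\pi_q S$. In even degrees it is $\bZ/2$, generated by $\mu_q$, if $q \equiv 2$ modulo $8$, and it is zero otherwise.

In Diagram \ref{eq:general} the ring $\bZ[1/2][C_2]$ has two factors, and the diagonal copy of $K(\bZ)$ lifts to $K(\bZ[C_2])$. The restrictions of $\partial$ to the two factors are therefore negatives of each other. So up to sign, the map $\partial : \tau_{\geq 2} K(\bZ) \to E$ in Diagram \ref{eq:fund} is induced by the trivial module, that is, by the ring map $\bZ \to D$.

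\begin{proposition} \label{prop:two}
The map $\partial : K_{2n+1}(\bZ) \to \bW_n(\bF_2)$ has image of order $2$ for $n=1,2$ and is zero for $n \geq 3$. The map $\rK_{2n}(\bZ[C_2]) \to K_{2n}(\bZ)$ is split surjective for all $n \geq 1$.
\end{proposition}

\begin{proof}
The unit $S \to K(D)$ factors through $K(\bF_2)=H\bZ_2$. So $\partial$ is null on $\tau_{\geq 2} S$, and the map $\tau_{\geq 2} S \to \tau_{\geq 2} K(\bZ)$ lifts to $\rK(\bZ[C_2])$. Since $\mu_{8k+2}$ has order $2$, this gives the splitting. It also shows that $\partial$ and $\partial f$ have the same image.

The Bott map $\Sigma^2 ku \to ku$ is zero in mod $2$ homology, so the Hurewicz image of the generator of $\pi_{2n+1} \Sigma^3 ku$ is divisible by $2^{n-1}$. As $E$ is an $H\bZ$-module, $\partial f$ extends to a map
\[ \psi : H_*(\Sigma^3 ku;\bZ_2) \to \pi_* E, \]
and the image of $\partial$ lies in $2^{n-1} \bW_n$. This group is zero for $n \geq 3$.

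For $n=1$ we use Dunwoody's theorem that $K_2(\bZ[C_2])$ has order $4$ \cite{Du}. It implies that $\rK_2(\bZ[C_2]) \to K_2(\bZ)$ is an isomorphism, so $\partial$ maps onto $\bW_1=\bZ/2$.

For $n=2$ we have $\bW_2=\bZ/4$. The group $H_5(\Sigma^3 ku;\bZ_2)$ is free on a class $y_5$, and the generator of $\pi_5$ has Hurewicz image $2y_5$. In mod $2$ homology $Sq^2_* y_5=y_3$, where $y_3$ is the bottom class. It suffices to show that $\psi(y_5)$ generates $\bW_2$. We check this with the trace map from $E$ to $\HH(D/\bF_2)$, which is $H\bZ_2$-linear. The target has homotopy $\bF_2[x] \otimes E(\sigma x)$, and the trace is an isomorphism on $\pi_3$.

The trace of $\psi(y_i)$ is $\phi(\bar{y}_i)$, where $\bar{y}_i$ is the image of $y_i$ in $H_*(T(\bZ);\bF_2)$ and
\[ \phi : H_*(T(\bZ);\bF_2)=H_*(H\bZ;\bF_2) \otimes E(\sigma \bar{\xi}_1^2) \otimes P(\sigma \bar{\xi}_2) \to \HH_*(D/\bF_2) \]
is induced by the map of commutative $\bF_2$-algebras $H\bF_2 \sma H\bZ \to D$. Here $E(-)$ and $P(-)$ denote exterior and polynomial algebras. The map $\phi$ is multiplicative and commutes with $\sigma$, and $\phi(\bar{\xi}_2)=0$ because $\pi_3 D=0$.

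In degree $3$ the source of $\phi$ has basis $\bar{\xi}_2$, $\sigma \bar{\xi}_1^2$. By the case $n=1$ we have $\phi(\bar{y}_3) \neq 0$. So $\bar{y}_3 \equiv \sigma \bar{\xi}_1^2$ modulo $\bar{\xi}_2$, and $\phi(\bar{\xi}_1^2)=x$. In degree $5$ the source has basis $\bar{\xi}_1^2 \bar{\xi}_2$, $\bar{\xi}_1^2 \sigma \bar{\xi}_1^2$. The class $\bar{y}_5$ does not lie in the subcomodule $H_*(H\bZ;\bF_2)$, since $Sq^2_* \bar{y}_5=\bar{y}_3$ does not. Hence $\phi(\bar{y}_5)=x \sigma x \neq 0$, and $\psi(y_5)$ is not divisible by $2$.
\end{proof}

\section{The $K$-groups of the integral group rings} \label{s:proofs}

We can now prove the two theorems from the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Before completion, the source and target of $\rho_q$ are finitely generated \cite{Ku}. The ideal $\fp$ becomes a unital ring after inverting $p$, so $\rho_q$ becomes an isomorphism by Charney's excision theorem \cite{Ch}. The kernel and cokernel of $\rho_q$ are thus finite $p$-groups, and they can be computed after $p$-completion. A retraction onto the kernel after completion restricts to one before completion. Moreover, after completion we have $K_q(\cO,\fp) \cong K_q(\cO[1/p])$ for $q \geq 2$. So it is enough to consider the top row of Diagram \ref{eq:fund}, which by Proposition \ref{prop:E} gives exact sequences
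\begin{multline*}
0 \to \rK_{2n+1}(\bZ[C_p]) \to K_{2n+1}(\cO[1/p]) \xrightarrow{\partial} \bW_n \\
\to \rK_{2n}(\bZ[C_p]) \to K_{2n}(\cO[1/p]) \to 0.
\end{multline*}

For $p=2$ the result is Proposition \ref{prop:two}, since $\bW_2/2 \cong \bW_1$. Let $p$ be odd, and recall that $\partial$ factors through $\tau_{\geq 2} K(L)$.

If $n>p$, then Corollary \ref{cor:stable} and Proposition \ref{prop:middle} show that $\partial$ is zero, both integrally and with $\bZ/p^l$ coefficients for every $p^l$ up to the exponent of $\bW_n$. So $\rho_{2n+1}$ is an isomorphism, $\rho_{2n}$ has kernel $\bW_n$, and Lemma \ref{lem:split} provides the splitting.

If $n \leq p$, the image of $\partial$ is $Z_n$ by Corollary \ref{cor:upper} and Proposition \ref{prop:lower}; here we use that $c_n$ is defined over $\cO[1/p]$. So $\rho_{2n+1}$ has cokernel of order $p$, and $\rho_{2n}$ has kernel $\bW_n/Z_n \cong \bW_{n-1}$. This group is killed by $p$. By Lemma \ref{lem:cn}, the image of $\partial$ with mod $p$ coefficients maps to zero in it. Hence Lemma \ref{lem:split} applies again.
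\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sylow}]
By a theorem of Witt, the simple factors of $\bQ_p[\Gamma]$ have Schur index dividing $p-1$ \cite{Ya}. The $K$-theory of a central simple algebra agrees with that of its center after inverting the index. So $K(\bQ_p[\Gamma])$ is a finite wedge of spectra $K(M)$, with $M$ a finite extension of $\bQ_p$. By Proposition \ref{prop:EGamma}, the spectrum $E(\Gamma)$ is an $H\bZ$-module with no even homotopy, and $\pi_{2n+1} E(\Gamma)$ is killed by $p^{s(n,1)}$. Corollary \ref{cor:stable} therefore applies to the lower map $\partial$ in Diagram \ref{eq:general}, and the upper map factors through the lower one. The result follows from the long exact sequence of the top row and Lemma \ref{lem:split}.
\end{proof}

\end{document}
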